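# The fundamental gap conjecture for convex potentials on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental gap of $-\Delta+V$ exceeds $3\pi^2/D^2$ for every $n\ge2$, every convex domain $\Omega\subseteq\mathbb S^n$ of diameter $D$, and every convex potential $V$. We also prove that on the hemisphere, and on every other convex domain of diameter $\pi$, the constant potentials are the only minimisers of the gap among convex potentials. Neither proof uses log-concavity of the first eigenfunction.

## 1. Introduction

Let $\Omega\subseteq\mathbb S^n$ be a *convex domain*, that is, a non-empty, open, geodesically convex subset of an open hemisphere, and let $V\colon\Omega\to\mathbb R$ be geodesically convex. Write $\lambda_1(\Omega;V)<\lambda_2(\Omega;V)\le\cdots$ for the Dirichlet eigenvalues of $-\Delta+V$, and
$$\Gamma(\Omega;V):=\lambda_2(\Omega;V)-\lambda_1(\Omega;V)$$
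for the *fundamental gap*. We omit $V$ from the notation when $V=0$. This article proves two theorems.

**Theorem 1.** *Let $n\ge2$, let $\Omega\subseteq\mathbb S^n$ be a convex domain of diameter $D$, and let $V$ be convex on $\Omega$. Then*
$$\Gamma(\Omega;V)>\frac{3\pi^2}{D^2}.$$

The constant $3\pi^2$ is optimal, as one sees by transplanting small, thin Euclidean cylinders with the gnomonic projection.

**Theorem 2.** *Under the same assumptions,*
$$\Gamma(\Omega;V)\ \ge\ 1+\sqrt{(n-1)^2+4\lambda_1(\Omega)}\ \ge\ n+2,$$
*and the first inequality is strict unless $V$ is constant. If $D=\pi$, then $\Gamma(\Omega;V)\ge\Gamma(\Omega)$, with equality if and only if $V$ is constant.*

#### Motivation

Clutterbuck, Jäckel and Nguyen [CJN25] separate the Fundamental Gap Conjecture into two parts. The first asks for a lower bound on $\Gamma(\Omega;V)$ in terms of the diameter. The second asks whether constant potentials minimise the gap on a given domain. Both parts fail in hyperbolic space [BCN+22, CJN25]. On the sphere, the first part was known for $V=0$ and for potentials satisfying an additional condition.

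Theorem 1 proves the first part on the sphere in full. Theorem 2 proves the second part for all domains of diameter $\pi$. To our knowledge, these are the first domains of dimension $n\geq2$ on which it is shown to hold. They carry many convex potentials: for example, the distance to the centre of a hemisphere is convex on that hemisphere.

### 1.1. Background

Lavine [Lav94] showed that on an interval the constants are the only convex potentials of least gap. Andrews and Clutterbuck [AC11] proved $\Gamma(\Omega;V)\ge3\pi^2/D^2$ in $\mathbb R^n$. Lavine's theorem does not extend to $\mathbb R^n$ for $n\ge2$: building on Amato–Bucur–Fragalà [ABF24], Nguyen and Stancu [NS26] showed that constants minimise on no bounded convex domain. Jäckel [Jäc26] extended the examples of [CJN25] to negatively curved Hadamard manifolds.

On the sphere, the bound $3\pi^2/D^2$ for $V=0$ is due to Seto–Wang–Wei, He–Wei and Dai–Seto–Wei [SWW19, HW20, DSW21]. Cho, Wei and Yang [CWY25] treated potentials under the hypothesis
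$$2\lambda_1(\Omega;V)-V(x)-V(y)\ \ge\ 2\bigl(\bar\lambda_1-\tilde V(d(x,y)/2)\bigr)\qquad\text{for all }x,y\in\Omega. \tag{1.1}$$
Here $\tilde V$ is a modulus of convexity of $V$, and $\bar\lambda_1$ is the first eigenvalue of a one-dimensional model. For $\tilde V=0$ this forces $V<\lambda_1(\Omega;V)$ everywhere. They also note that it is unclear whether the remark on potentials in [SWW19] holds as stated.

The case $V=0$ of Theorem 2 was recently proved by Lu, Seto and Tuerkoen [LST26], who show that equality then holds exactly when $D=\pi$. All these lower bounds on the sphere rest on a concavity property of the first eigenfunction.

### 1.2. Strategy

We compare the two nodal domains of a second eigenfunction directly with the ground state energy of $\Omega$. Let $\gamma\colon[-s,s]\to\Omega$ be a geodesic from one nodal domain to the other. Convexity gives
$$V(\gamma(t))+V(\gamma(-t))\le V(\gamma(s))+V(\gamma(-s))\qquad\text{for }|t|\le s,\tag{1.2}$$
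so we apply a maximum principle to the four points $\gamma(\pm s)$, $\gamma(\pm t)$.

The difficulty is that on the sphere the inner points move faster than the outer ones. The Laplacian at $\gamma(\pm t)$ appears with the factor $1/\kappa$, where $\kappa=\cos^2s/\cos^2t$, but the potential does not. The resulting error is a multiple of $V-\lambda_1$. It has no pointwise sign, which is the reason for (1.1).

The new idea is to make $\kappa$ an argument of the barrier function. For a suitable variation of $(s,t)$, all mixed derivatives between $\kappa$ and the space variable cancel. The barrier can then be built from variational problems, in which a larger coefficient in front of $-\Delta$ helps. For Theorem 2 the barrier comes from a ground state in two extra dimensions. For Theorem 1 it is affine in $\kappa$ and is found by duality. Its existence reduces to an explicit inequality in one space dimension.

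Several ingredients are classical. Multi-point maximum principles go back to Korevaar [Kor83]. Our variations of $\gamma$ are those of [AC11, SWW19], and correspond to the mirror coupling of Kendall and Cranston [Ken86, Cra91]. Interpolating between two domains is familiar from the Brunn–Minkowski inequality for $\lambda_1$ [BL76, BCR26]. The duality step is modelled on Donsker and Varadhan [DV75].

### 1.3. Structure of the article

Section 2 fixes notation and reduces lower bounds for $\lambda_2$ to the construction of a barrier. Section 3 gives the two constructions and proves Theorem 2. Section 4 verifies the one-dimensional inequality and proves Theorem 1.

## 2. Set up

### 2.1. Notation and a bound for the first eigenvalue

A convex function on $\Omega$ is locally Lipschitz and bounded below. We define $-\Delta+V$ by closing its quadratic form on $C_c^\infty(\Omega)$. The spectrum is discrete and the eigenfunctions are $C^2$ in $\Omega$. Throughout,
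$$\lambda_i:=\lambda_i(\Omega;V)\ \ (i=1,2),\qquad \lambda_0:=\lambda_1(\Omega),\qquad N:=\frac{n-1}2,\qquad \Lambda:=\lambda_0+N^2,\qquad k:=\frac\pi D\ge1 .$$

**Lemma 2.1.** *We have $\Lambda\ge2.34\,k^2-0.15$.*

*Proof.* By the spherical isodiametric inequality [BS20], the volume of $\Omega$ is at most that of a ball $B_R$ of radius $R=D/2$. (For $D=\pi$ this is clear.) The spherical Faber–Krahn inequality [Spe73] then gives $\lambda_0\ge\lambda_1(B_R)$.

Let $f(r)$ be the ground state of the Euclidean $n$-ball of radius $R$. Its eigenvalue is $j^2/R^2$ with $j\ge j_{0,1}>2.404$. On $B_R$, the positive function $w=(r/\sin r)^Nf$ satisfies
$$-\frac{\Delta w}{w}=\frac{j^2}{R^2}-N^2+N(N-1)\Bigl(\frac1{\sin^2r}-\frac1{r^2}\Bigr).$$
The last bracket lies in $[0,0.6]$ and $N(N-1)\ge-\frac14$. Barta's inequality gives the claim. $\square$

### 2.2. A maximum principle for four points

Let $\mathcal T:=\{(s,t):0<s<D/2,\ 0\le t\le s\}$. On $\mathcal T$ put
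$$\kappa:=\frac{\cos^2s}{\cos^2t},\qquad \ell:=\tfrac12\log\kappa,\qquad g:=\frac1\kappa-1=\frac{\sin^2s-\sin^2t}{\cos^2s}=\tan^2s-\frac{\tan^2t}{\kappa}.$$
Thus $\cos^2(D/2)\le\kappa\le1$ and $\kappa g=1-\kappa$.

A *model* is a pair $(\psi,\xi)$, where $\psi$ is smooth and odd on $(-D/2,D/2)$ and $\xi$ is smooth and positive on $(0,D/2)$. For $y\in\mathbb R$ put $\psi_y:=\psi+y\tan$ and
$$H(s,t,y):=\bigl(\xi'+\xi^2-2\xi\psi_y\bigr)(s)+\frac1{\cos^2s}\Bigl[\cos^2r\,\bigl(\psi_y(r)^2-\psi'(r)\bigr)\Bigr]_{r=t}^{r=s}.\tag{2.1}$$
The coefficient of $y^2$ is $g\ge0$, so $H$ is convex in $y$. Below, $\Delta$ and $\nabla$ act on the variable $x\in\mathbb S^n$.

**Lemma 2.2 (Strategy).** *Fix a model and $\mu\in\mathbb R$. Suppose that for all compact sets $K\subset\Omega$ and $\Sigma\subset\mathcal T$ there is a function $\Phi(x,\ell)$, of class $C^2$ near $K\times\ell(\Sigma)$ in $\Omega\times(-\infty,0]$, such that*
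$$\kappa^{-1}\bigl(\Delta\Phi+|\nabla\Phi|^2\bigr)+g\,(\Phi_{\ell\ell}-N^2)+H(s,t,\Phi_\ell)\ \le\ V-\mu\qquad\text{on }K\times\Sigma.\tag{2.2}$$
*Then $\lambda_2\ge\mu$.*

*Proof.* **Step 1: a maximum point.** Let $\delta>0$. By exhausting two nodal domains of a second eigenfunction, we find smooth domains $\Omega_\pm\Subset\Omega$ with disjoint closures and $\lambda_1(\Omega_\pm;V)\le\lambda_2+\delta$. Let $w^\pm$ be the logarithms of their ground states. They tend to $-\infty$ at $\partial\Omega_\pm$, and
$$\Delta w^\pm+|\nabla w^\pm|^2\ge V-\lambda_2-\delta.\tag{2.3}$$
The segments joining $\overline{\Omega_-}$ to $\overline{\Omega_+}$ fill a compact set $K\subset\Omega$. Their half-lengths lie in an interval $[s_0,s_1]\subset(0,D/2)$. Take $\Phi$ for this $K$ and for $\Sigma=\mathcal T\cap\{s_0\le s\le s_1\}$.

Choose $f(s,t)$, even in $t$, with
$$f_s=\xi(s)-\psi(s)+N\tan s,\qquad f_t=\psi(t)-N\tan t .$$
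For orthonormal $o,\mathbf e\in\mathbb R^{n+1}$ let $\gamma(r)=\cos r\,o+\sin r\,\mathbf e$. On the set where $\gamma(\pm s)\in\Omega_\pm$ and $|t|\le s<D/2$, consider
$$Z(o,\mathbf e,s,t):=\frac12\sum_\pm\Bigl(w^\pm(\gamma(\pm s))-\Phi(\gamma(\pm t),\ell)\Bigr)-f(s,t).$$
This function attains its maximum. Since it is even in $t$, we may assume $t\ge0$ there. From now on everything is evaluated at this point.

The quantities $w$ and $\Phi$ are evaluated at $\gamma(\pm s)$ and $\gamma(\pm t)$ respectively. For such a pair of values $\phi^\pm$ write
$$\langle\phi\rangle=\tfrac12(\phi^++\phi^-),\qquad\{\phi\}=\tfrac12(\phi^+-\phi^-),$$
so that $\langle\phi^2\rangle=\langle\phi\rangle^2+\{\phi\}^2$. Complete $o,\mathbf e$ to an orthonormal basis by $\mathbf e_1,\dots,\mathbf e_{n-1}$. A subscript $j\geq1$ denotes a covariant derivative along $\mathbf e_j$, and a subscript $0$ one along $\gamma'$. Put $P=\{w_0\}$, $Q=\{\Phi_0\}$ and $y=\langle\Phi_\ell\rangle$.

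**Step 2: rotating the geodesic.** Rotations in the planes $(o,\mathbf e)$, $(o,\mathbf e_j)$ and $(\mathbf e,\mathbf e_j)$ move $\gamma(r)$ with velocities $\gamma'(r)$, $\cos r\,\mathbf e_j$ and $\sin r\,\mathbf e_j$. Hence
$$\langle w_0\rangle=\langle\Phi_0\rangle,\qquad\cos s\,\langle w_j\rangle=\cos t\,\langle\Phi_j\rangle,\qquad\sin s\,\{w_j\}=\sin t\,\{\Phi_j\}.$$
Since $\sin t\le\sin s$ and $\kappa\le1$, it follows that
$$\langle|\nabla w|^2\rangle-P^2\le\kappa^{-1}\bigl(\langle|\nabla\Phi|^2\rangle-Q^2\bigr).\tag{2.4}$$
Under the rotation in the plane $(o,\mathbf e_j)$, the covariant acceleration of $\gamma(r)$ is $\sin r\cos r\,\gamma'(r)$. We sum the second derivative tests over $j$ and divide by $\cos^2s$ to get
$$\sum_{j\geq1}\langle w_{jj}\rangle+2N\tan s\,P\le\kappa^{-1}\Bigl(\sum_{j\geq1}\langle\Phi_{jj}\rangle+2N\tan t\,Q\Bigr).\tag{2.5}$$

**Step 3: varying $s$ and $t$.** Consider
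$$\mathcal L:=\partial_s^2+2q\,\partial_s\partial_t+\kappa^{-1}\partial_t^2,\qquad q:=\frac{\tan t}{\kappa\tan s}.$$
Its coefficient matrix is non-negative because $\kappa q^2=\sin^2t/\sin^2s\le1$. If $t=s$, it equals $(\partial_s+\partial_t)^2$ and so is tangent to the constraint. Therefore $\mathcal LZ\le0$ in all cases. From $\ell_s=-\tan s$ and $\ell_t=\tan t$ we obtain
$$q\ell_s+\kappa^{-1}\ell_t=0,\qquad\mathcal L\ell=0,\qquad\ell_s^2+2q\ell_s\ell_t+\kappa^{-1}\ell_t^2=g .$$
The first identity removes the mixed derivatives $\Phi_{0\ell}$. The terms of $\mathcal Lf$ containing $N$ cancel. Thus
$$\langle w_{00}\rangle\le\kappa^{-1}\langle\Phi_{00}\rangle+g\langle\Phi_{\ell\ell}\rangle+\xi'(s)-\psi'(s)+\kappa^{-1}\psi'(t).\tag{2.6}$$
At the maximum, $Z_t=-Z_s=:\sigma\ge0$, and $\sigma=0$ unless $t=s$. In other words,
$$P-N\tan s=\xi(s)-\psi_y(s)-\sigma,\qquad Q-N\tan t=-\psi_y(t)-\sigma .$$
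If $t=s$, then $\sigma$ contributes $-2\sigma\xi(s)\le0$ to the difference of the squares of these two expressions. So in all cases
$$(P-N\tan s)^2-\kappa^{-1}(Q-N\tan t)^2\le(\xi-\psi_y)^2(s)-\kappa^{-1}\psi_y(t)^2.\tag{2.7}$$

**Step 4: conclusion.** Add (2.4), (2.5) and (2.6), complete the squares in $P$ and $Q$, and apply (2.7). This gives
$$\bigl\langle\Delta w+|\nabla w|^2\bigr\rangle\le\kappa^{-1}\bigl\langle\Delta\Phi+|\nabla\Phi|^2\bigr\rangle+g\bigl(\langle\Phi_{\ell\ell}\rangle-N^2\bigr)+H(s,t,y).$$
By convexity, $H(s,t,y)\le\langle H(s,t,\Phi_\ell)\rangle$. Now (2.2) and (2.3) yield
$$\tfrac12\sum_\pm V(\gamma(\pm s))-\lambda_2-\delta\ \le\ \tfrac12\sum_\pm V(\gamma(\pm t))-\mu .$$
By (1.2), $\mu\le\lambda_2+\delta$, and $\delta$ was arbitrary. $\square$

## 3. Construction of barriers

### 3.1. Proof of Theorem 2

Take the model $\psi=0$, $\xi=\cot$. Then $H=-1-2y+gy^2$. For $\Phi=\log\Psi$, the left side of (2.2) becomes
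$$\frac{(1+g)\Delta\Psi+g\Psi_{\ell\ell}-2\Psi_\ell}{\Psi}-N^2g-1.\tag{3.1}$$
Let $M$ be the round two-sphere of radius $\frac12$, and let $\tau\in[0,\frac\pi2]$ be the distance to a pole. Substitute $\ell=\log\cos\tau$, so that $g=\tan^2\tau$. Then
$$g\,\partial_\ell^2-2\partial_\ell=\partial_\tau^2+2\cot(2\tau)\,\partial_\tau,$$
which is the Laplacian $\Delta_M$ on radial functions.

For $g\ge0$, write the first Dirichlet eigenvalue of $-(1+g)\Delta+V$ on $\Omega$ as $\lambda_1+g\lambda_0+\theta(g)$. Splitting the Rayleigh quotient shows that $\theta\ge0$. If $\theta(g)=0$ for some $g>0$, then one positive function is the ground state of both $-\Delta+V$ and $-\Delta$, and so $V$ is constant.

Let $\mu_0$ be the first Dirichlet eigenvalue of $-\Delta_M+\Lambda g+\theta(g)$ on $\{\tau<\frac\pi2\}$. The positive function $\cos^{\sqrt\Lambda}\tau$ solves $(-\Delta_M+\Lambda g)u=2\sqrt\Lambda\,u$. Hence $\mu_0\ge2\sqrt\Lambda$. Since $\mu_0$ is attained, this inequality is strict unless $V$ is constant.

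Let $K$, $\Sigma$ and $\delta>0$ be given. Choose a smooth domain $\Omega'$ with $K\subset\Omega'\Subset\Omega$, and a disc $U=\{\tau<\tau_1\}$ with $\tau_1<\frac\pi2$ that contains all values of $\tau$ on $\Sigma$. Choose a smooth $\tilde V$ with $V-\delta\le\tilde V\le V$ on $\overline{\Omega'}$. Let $\Psi>0$ be the Dirichlet ground state of
$$-(1+g)\Delta-\Delta_M+\tilde V+N^2g\qquad\text{on }\Omega'\times U.$$
It is smooth and radial in $U$, hence a smooth function of $(x,\ell)$. Estimating its Rayleigh quotient first in $x$ and then on $U$ shows that its eigenvalue is at least $\lambda_1+\mu_0-\delta$. So (3.1) is at most $V-(\lambda_1+1+\mu_0-\delta)$. Lemma 2.2 now gives
$$\Gamma(\Omega;V)\ge1+\mu_0\ge1+2\sqrt\Lambda,\tag{3.2}$$
and the second inequality is strict for non-constant $V$. Since $\Omega$ lies in a hemisphere, $\lambda_0\ge n$, and so $1+2\sqrt\Lambda\ge n+2$.

Finally, let $D=\pi$. Then $\Omega$ is a union of meridians joining two points $\pm o$. The product of the ground state of $-\Delta$ with $x\mapsto x\cdot o$ is a Dirichlet eigenfunction with eigenvalue $\lambda_0+1+2\sqrt\Lambda$ [LST26, Section 4]. Hence $\Gamma(\Omega)=1+2\sqrt\Lambda$, and the last assertion follows. $\square$

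### 3.2. Barriers that are affine in $\kappa$

To make use of the diameter, we look for a barrier of the form
$$\Phi=\kappa\chi_0(x)+(1-\kappa)\chi_1(x),\qquad z:=2(\chi_0-\chi_1).\tag{3.3}$$
Then $\Phi_\ell=\kappa z$ and $\Phi_{\ell\ell}=2\kappa z$. The next proposition produces $\chi_0$ and $\chi_1$.

**Proposition 3.1.** *Let $K\subset\Omega$ and $\Sigma\subset\mathcal T$ be compact. Let $G(z,s,t)$ be continuous on $\mathbb R\times\Sigma$ and convex in $z$. Assume that there are numbers $a_0>0$, $1\le b\le1+\cos(D/2)$ and $z_0\in\mathbb R$, and a locally bounded Borel function $\Theta$, such that*
$$G(z,s,t)\le\Theta(z)\bigl(g-a_0e^{-bz}\bigr)\ \text{ everywhere},\qquad G(z_0,s,t)\le0\ \text{ if }g=0.\tag{3.4}$$
*Then for every $\delta>0$ there are $\chi_0,\chi_1\in C^\infty(\mathbb S^n)$ such that, on $K\times\Sigma$,*
$$J[\chi]:=\Delta\chi_0+g\Delta\chi_1+\kappa\,|\nabla\chi_0+g\nabla\chi_1|^2+G(2\chi_0-2\chi_1,s,t)+g\lambda_0\ <\ V-\lambda_1+\delta .$$

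*Proof.* Suppose not. The map $\chi\mapsto J[\chi]$ is pointwise convex. Hence the continuous functions on $K\times\Sigma$ that lie above $J[\chi]-V+\lambda_1-\delta$ for some $\chi$ form a convex set. This set misses the open cone of negative functions. The Hahn–Banach theorem gives a probability measure $\nu$ on $K\times\Sigma$ with
$$\int J[\chi]\,d\nu\ \ge\ \int V\,d\nu-\lambda_1+\delta\qquad\text{for all }\chi.\tag{3.5}$$

Choose smooth positive probability densities on $SO(n+1)$ that converge to the point mass at the identity. Let $\nu_i$ be the average of the rotations of $\nu$ against the $i$-th density. Since $J$ commutes with rotations, the left side of (3.5) may be replaced by $\int J[\chi]\,d\nu_i$.

Let $\rho_0$ and $\rho_1$ be the densities of the $\mathbb S^n$-marginals of $\nu_i$ and $g\,\nu_i$. They are smooth and $\rho_0>0$. Either $\rho_1>0$ or $\rho_1\equiv0$. Assume first that $\rho_1>0$, and define $z$, $\chi_0$, $\chi_1$ by
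$$\frac{\rho_1}{\rho_0}=a_0e^{-bz},\qquad\chi_0=\tfrac12\log\rho_0,\qquad\chi_1=\chi_0-\tfrac z2 .$$
By (3.4),
$$\int G\,d\nu_i\le\int\Theta(z)\bigl(\rho_1-a_0e^{-bz}\rho_0\bigr)=0.$$
Moreover,
$$\kappa|\nabla\chi_0+g\nabla\chi_1|^2=|\nabla\chi_0|^2+g|\nabla\chi_1|^2-\tfrac14\kappa g|\nabla z|^2,$$
and $\kappa\ge\cos^2(D/2)\ge(b-1)^2$. Integration by parts gives
$$\int\rho_0\bigl(\Delta\chi_0+|\nabla\chi_0|^2\bigr)=-\int|\nabla\sqrt{\rho_0}|^2,$$
$$\int\rho_1\bigl(\Delta\chi_1+|\nabla\chi_1|^2\bigr)=-\int|\nabla\sqrt{\rho_1}|^2+\frac{(b-1)^2}4\int\rho_1|\nabla z|^2 .$$
Inserting all of this in (3.5), we find
$$\int|\nabla\sqrt{\rho_0}|^2+\int|\nabla\sqrt{\rho_1}|^2+\int V\,d\nu\ \le\ \lambda_1+\lambda_0\int g\,d\nu-\delta.\tag{3.6}$$
If $\rho_1\equiv0$, the same inequality follows by taking $z\equiv z_0$.

By (3.6), along a subsequence $\sqrt{\rho_0}$ and $\sqrt{\rho_1}$ converge weakly in $H^1(\mathbb S^n)$ and strongly in $L^2$ to functions $f_0$ and $f_1$. Their squares are the densities of the marginals of $\nu$ and $g\,\nu$. In particular both vanish outside $K$, and (3.6) gives
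$$\int\bigl(|\nabla f_0|^2+Vf_0^2\bigr)+\int|\nabla f_1|^2\ \le\ \lambda_1\int f_0^2+\lambda_0\int f_1^2-\delta .$$
This contradicts the variational characterisations of $\lambda_1$ and $\lambda_0$. $\square$

## 4. The diameter estimate

Theorem 2 will cover $k\le5/4$. In Sections 4.1–4.3 we assume $k\ge5/4$ and verify (3.4) for an explicit model.

### 4.1. Choice of model

Put $\varepsilon:=k^{-2}$. We distinguish four ranges $\varepsilon_-\le\varepsilon\le\varepsilon_+$, with the following parameters.

| | I | II | III | IV |
|---|---|---|---|---|
| $k$ | $[2,\infty)$ | $[\frac32,2]$ | $[\frac43,\frac32]$ | $[\frac54,\frac43]$ |
| $\varepsilon_-,\ \varepsilon_+$ | $0,\ \frac14$ | $\frac14,\ \frac49$ | $\frac49,\ \frac9{16}$ | $\frac9{16},\ \frac{16}{25}$ |
| $m_-,\ m_+$ | 2.46, 3 | 3, 3.75 | 3, 4.54 | 3, 5.33 |
| $\alpha$ | 0.4 | 0.5 | 0.6 | 0.7 |
| $a$ | 0.4 | 0.47 | 0.5 | 0.56 |
| $b$ | 1.7 | 1.5 | 1.38 | 1.3 |

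In each range $b\le1+\cos(D/2)$. With $p:=1-\alpha\varepsilon$, we take
$$\psi(r):=pk\tan kr+\alpha\tan r,\qquad\xi(r):=k\cot kr+\tfrac1{10}\tan r .$$
This is a perturbation of the pair $(k\tan kr,\ k\cot kr)$ associated with an interval of length $D$. We set
$$G(z,s,t):=H(s,t,\kappa z)+g\,(2\kappa z-\Lambda)+3k^2+0.001.\tag{4.1}$$
This function is continuous, and convex in $z$.

For $0<r<D/2$ define $v(r)>0$ and $m(r)$ by
$$v=\frac{\tan kr}{k\tan r}-1,\qquad(k^2-1)\tan^2r=m\,\frac v{1+v}.$$

**Lemma 4.1.** *We have $m_-\le m\le m_+$ and*
$$v'\tan r=(m-1)v+\frac{m\,v^2}{1-\varepsilon}.\tag{4.2}$$
*In particular, $v$ is increasing.*

*Proof.* Formula (4.2) follows by differentiation. Next,
$$m=(k^2-1)\,\frac{\sin r\tan r\sin kr}{\cos r\sin kr-k\sin r\cos kr}.$$
Differentiating the numerator and the denominator shows that $m(r)$ is the mean over $(0,r)$, with weight $\sin u\sin ku$, of the function
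$$u\mapsto3+\tan u\,(k\cot ku-2\cot2u).$$
By the Laurent series of $\cot$, this function is increasing for $k\le2$ and decreasing for $k\ge2$. Hence $m$ is monotone and lies between its limit $3$ at $r=0$ and its limit at $r=D/2$. The latter is
$$(k^2-1)\tan^2\frac\pi{2k}=\frac{\pi^2}4\,\frac{(1-\varepsilon/4)^2}{1-\varepsilon}\prod_{j\ge2}\Bigl(\frac{1-\varepsilon/(2j)^2}{1-\varepsilon/(2j-1)^2}\Bigr)^2 .$$
This increases with $\varepsilon$. At $\varepsilon=0,\frac14,\frac49,\frac9{16},\frac{16}{25}$ it equals $2.467\ldots$, $3$, $3.75$, $4.533\ldots$, $5.328\ldots$. $\square$

Substituting the model in (2.1) gives
$$H+3k^2=H_0(s,y)+k^2g\bigl(1+\alpha(1-\varepsilon)+2y+\varepsilon y^2\bigr)+\frac{k^2p}{\cos^2s}\Bigl[\sin^2r\;v\,(2y-\alpha v)\Bigr]_{r=t}^{r=s}.\tag{4.3}$$
Here $H_0:=\xi'+\xi^2-2\xi\psi_y+3k^2$. With $v$ and $m$ evaluated at $s$, it equals
$$H_0=0.3-2y+\frac v{1+v}\Bigl(2\alpha-0.2+2y-\frac{m\,(2-1.1\varepsilon+2\varepsilon y+2pv)}{10(1-\varepsilon)}\Bigr).\tag{4.4}$$

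### 4.2. Upper bounds for $G$

We use the following constants.

| | I | II | III | IV |
|---|---|---|---|---|
| $A$ | 0.108 | 0.11 | 0.184 | 0.253 |
| $B$ | 0.492 | 0.7 | 0.792 | 0.831 |
| $C$ | 2 | 1.8 | 1.52 | 1.229 |
| $\beta_0$ | 0.94 | 0.927 | 0.94 | 0.949 |
| $\beta_1$ | 2.5 | 2.89 | 3.13 | 3.28 |
| $\beta_2$ | 3.34 | 2.89 | 2.52 | 2.2 |
| $\beta_3$ | 3.34 | 3.12 | 2.83 | 2.48 |
| $c$ | 0.99 | 0.9 | 0.6 | 0.43 |
| $E_0$ | 0.307 | 0.306 | 0.311 | 0.318 |

For $y\ge0$ put
$$E(y):=0.301-2y+\bigl(\sqrt{A+B+Cy}-\sqrt B\bigr)^2,\qquad F(y):=-\beta_0+\beta_1y+\beta_2y^2+\beta_3y^3 .$$
Both functions are convex, $E$ is decreasing, $F$ is increasing, and $E(0)\le E_0$.

**Lemma 4.2.** *For $z\ge0$ and $\zeta\ge0$,*
$$G(z,s,t)\le E(\kappa z)+k^2g\,F(\kappa z),\tag{4.5}$$
$$G(-\zeta,s,t)\le E_0+2\zeta+\tfrac14\zeta^2-k^2g\,(\beta_0+2c\zeta).\tag{4.6}$$

*Proof.* We twice use the following consequence of the arithmetic–geometric mean inequality:
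$$X\frac v{1+v}-Yv\le\bigl(\sqrt X-\sqrt Y\bigr)^2\qquad\text{for }X,Y,v\ge0.\tag{4.7}$$

Let $y=\kappa z\ge0$. The fraction inside the bracket in (4.4) increases with $m$ and with $\varepsilon$. Evaluating it at $(m_-,\varepsilon_-)$ shows that the bracket is at most $A+Cy-Bv$. So (4.7) gives $H_0+0.001\le E(y)$.

By (4.2), the derivative of $\sin^2r\;v(2y-\alpha v)$ with respect to $\sin^2r$ equals
$$(m+1)yv-m\alpha v^2+\frac{m\,v^2(y-\alpha v)}{1-\varepsilon}\ \le\ \frac{(m+1)^2}{4m\alpha}\,y^2+\frac{4m}{27\alpha^2(1-\varepsilon)}\,y^3 .$$
By the mean value theorem, the last term of (4.3) is at most $k^2gp$ times the right side with $m=m_+$. Together with Lemma 2.1 this proves (4.5), because the table satisfies
$$\beta_0\le1.34-\alpha+(\alpha-0.15)\varepsilon_-,\qquad\beta_1\ge2+2\varepsilon_+,$$
$$\beta_2\ge\varepsilon_-+\Bigl(\frac1\alpha-\varepsilon_-\Bigr)\frac{(m_++1)^2}{4m_+},\qquad\beta_3\ge\frac{4m_+(1-\alpha\varepsilon_+)}{27\alpha^2(1-\varepsilon_+)} .$$

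Now let $y=-\kappa\zeta\le0$, and put $T:=\varepsilon_+m_+/(1-\varepsilon_+)$. Then $T<10$ and $\tan^2s\le T\,v/(1+v)$. Hence
$$\xi(s)\tan s=\frac1{1+v}+\frac{\tan^2s}{10}\le1,$$
and so $H_0(s,y)+0.001\le E_0-2y$. Since $v(2y-\alpha v)$ is decreasing in $r$, the last term of (4.3) is at most $2k^2g\,p\,v(s)\,y$. Finally, $-2y=2\zeta-2\kappa g\zeta$ and $gy^2=\kappa(1-\kappa)\zeta^2\le\zeta^2/4$. Therefore
$$G(-\zeta,s,t)\le E_0+2\zeta+\tfrac14\zeta^2-k^2g\Bigl(\beta_0+2\zeta\,\kappa\bigl(1+2\varepsilon+p\,v(s)\bigr)\Bigr).$$
It remains to show $\kappa(1+2\varepsilon+pv)\ge c$. We have $\kappa^{-1}\le1+\tan^2s\le1+Tv/(1+v)$. By (4.7), it suffices that
$$c+\bigl(\sqrt{cT}-\sqrt{1-\alpha\varepsilon_+}\bigr)^2\le1+2\varepsilon_- .$$
In the four ranges the left side is less than $0.993$, $1.48$, $1.72$ and $2.06$, so this holds. $\square$

### 4.3. Verification of the hypothesis of Proposition 3.1

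**Lemma 4.3.** *The function $G$ in (4.1) satisfies (3.4) with $a_0=\varepsilon a$ and $z_0=\frac15$.*

*Proof.* We need five more constants.

| | I | II | III | IV |
|---|---|---|---|---|
| $\eta$ | 0.007 | 0.012 | 0.015 | 0.018 |
| $d_0$ | 0.279 | 0.208 | 0.19 | 0.185 |
| $d_1$ | 4.24 | 4.43 | 4.48 | 4.46 |
| $d_2$ | 5.35 | 4.77 | 4.22 | 3.69 |
| $L$ | 3.5 | 3.66 | 3.75 | 3.66 |

They are chosen so that
$$\frac{\varepsilon_+E_0^2}{4\beta_0}\le\eta\le-E(\tfrac15),\qquad E_0+\eta\le a\beta_0,\qquad2\beta_3\le Lb^2,$$
and, comparing coefficients,
$$F(\tfrac15+\zeta)\le-d_0+d_1\zeta+d_2\zeta^2+\beta_3\zeta^3\qquad\text{for }\zeta\ge0 .$$
Put also
$$n_0=a\beta_0-E_0,\qquad n_1=2-a(b\beta_0+2c),\qquad n_2=a\bigl(\tfrac12b^2\beta_0+2bc\bigr)-\tfrac14 .$$
The following five inequalities hold. In each entry the left side is rounded up and the right side down.

| | | I | II | III | IV |
|---|---|---|---|---|---|
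| (a) | $n_1^2<4n_0n_2$ | .324 < .452 | .251 < .782 | .565 < .652 | .685 < .704 |
| (b) | $\frac b5(E_0+\eta)<a\,d_0$ | .107 < .111 | .096 < .097 | .090 < .095 | .088 < .103 |
| (c) | $(d_1-L)^2<4d_0(Lb-d_2)$ | .548 < .669 | .593 < .599 | .533 < .725 | .640 < .790 |
| (d) | $\frac{d_1}{eb}+\frac{4d_2}{(eb)^2}+\frac{27\beta_3}{(eb)^3}<1.1L$ | 2.84 < 3.85 | 3.48 < 4.02 | 3.85 < 4.12 | 3.97 < 4.02 |
| (e) | $\eta+1.1\,aLe^{-b/5}<-E(1.3)$ | 1.104 < 1.116 | 1.414 < 1.418 | 1.581 < 1.613 | 1.757 < 1.771 |

The second condition in (3.4) follows from (4.5), since $E(\frac15)<0$. We prove the first in three steps.

*Claim 1. The first condition in (3.4) holds for $z=-\zeta<0$, with $\Theta(z)=-k^2(\beta_0+2c\zeta)$.*

Using $e^{b\zeta}\ge1+b\zeta+\frac12b^2\zeta^2$ and (a), we get
$$ae^{b\zeta}(\beta_0+2c\zeta)-\bigl(E_0+2\zeta+\tfrac14\zeta^2\bigr)\ge n_0-n_1\zeta+n_2\zeta^2>0 .$$
The claim now follows from (4.6). $\blacksquare$

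*Claim 2. For all $z\ge0$ we have $E(z)+\eta+ae^{-bz}F(z)\le0$.*

Let $z\le\frac15$. By convexity,
$$E(z)+\eta\le(1-5z)(E_0+\eta),\qquad F(z)\le-(1-5z)\beta_0-5z\,d_0 .$$
The function $(1-5z)e^{bz}$ is concave on $[0,\frac15]$, so it is at most $1-5z+bz$ there. It therefore suffices to have
$$(1-5z+bz)(E_0+\eta)\le a\bigl((1-5z)\beta_0+5z\,d_0\bigr).$$
Both sides are affine in $z$. The inequality holds at $z=0$ since $E_0+\eta\le a\beta_0$, and at $z=\frac15$ by (b).

Now let $z=\frac15+\zeta$ with $\zeta\ge0$. By (c) and $2\beta_3\le Lb^2$,
$$F(z)\le L\zeta\bigl(1+b\zeta+\tfrac12b^2\zeta^2\bigr)\le L\zeta e^{b\zeta}.$$
By (d) and $\zeta^je^{-b\zeta}\le(j/eb)^j$, we also have $F(z)\le1.1\,Le^{b\zeta}$. Hence
$$ae^{-bz}F(z)\le aLe^{-b/5}\min(\zeta,1.1).$$
The right side is at most $-E(z)-\eta$. Indeed, this holds at $\zeta=0$, and at $\zeta=1.1$ by (e), and $E$ is convex and decreasing. $\blacksquare$

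*Claim 3. The first condition in (3.4) holds for $z\ge0$.*

By (4.5) and the convexity of $E$ and $F$, we have $G(z,s,t)\le\Xi(g)$, where
$$\Xi(g):=(1-\kappa)\bigl(E(0)+k^2gF(0)\bigr)+\kappa\bigl(E(z)+k^2gF(z)\bigr),\qquad\kappa=\frac1{1+g}.$$
Since $\kappa g=1-\kappa$, the function $\Xi$ is an affine function of $g$ plus
$$\kappa\,\bigl(E(z)-E(0)-k^2(F(z)-F(0))\bigr).$$
The coefficient of $\kappa$ is non-positive, so $\Xi$ is concave on $[0,\infty)$. Put $\varrho=ae^{-bz}$. At $g=\varepsilon\varrho$,
$$(1+g)\,\Xi(g)=\varepsilon\varrho\,\bigl(E(0)-\beta_0\varrho\bigr)+E(z)+\varrho F(z)\le\frac{\varepsilon E_0^2}{4\beta_0}+E(z)+\varrho F(z)\le0$$
by Claim 2. Hence $\Xi(g)\le\Xi'(\varepsilon\varrho)\,(g-\varepsilon\varrho)$ for all $g\ge0$. We take $\Theta(z):=\Xi'(\varepsilon\varrho)$, which is continuous in $z$. $\blacksquare$

The three claims prove the lemma. $\square$

### 4.4. Proof of Theorem 1

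Suppose first that $1\le k\le\frac54$. By (3.2) and Lemma 2.1,
$$\Gamma(\Omega;V)\ge1+2\sqrt{2.34\,k^2-0.15}.$$
The right side is concave in $k^2$. It exceeds $3k^2$ at $k=1$, and also at $k=\frac54$, where $4.74>4.6875$. So it exceeds $3k^2$ on the whole interval.

Now suppose that $k\ge\frac54$. Let $K\subset\Omega$ and $\Sigma\subset\mathcal T$ be compact, and let $\delta>0$. By Lemma 4.3, Proposition 3.1 applies to the function (4.1) and provides $\chi_0$ and $\chi_1$. For the barrier (3.3), the left side of (2.2) equals
$$J[\chi]-3k^2-0.001,$$
which is less than $V-(\lambda_1+3k^2+0.001-\delta)$ on $K\times\Sigma$. Applying Lemma 2.2 and letting $\delta\to0$, we obtain
$$\Gamma(\Omega;V)\ge3k^2+0.001>\frac{3\pi^2}{D^2}.\qquad\square$$
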